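\documentclass[aps,pra,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Memory Limit on the Time and Speed of an Autonomous Quantum Computer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how many steps a quantum computer can execute on schedule when it has no
external clock and its timing is controlled by $d$ levels with arbitrary
Markovian dynamics. We construct machines that sustain of order $d^4$ steps,
where $d^2$ was the best known order, and prove that the fourth power is optimal
if the timing noise is at most white jitter plus a random walk. Without any
assumption on the noise, the number of steps is $O(d^8\ln d)$. For the time of a
single step, the squared mean is at most $4d^2$ times the variance, and the
constant 4 is sharp. The resulting limits on the product of speed and running
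time hold for every type of interaction.
\end{abstract}

\maketitle

A computer has to perform the right operations, and it has to perform them at
the right moments. In the circuit model the second task is left to an outside
agent with a perfect watch. A self-contained computer must trigger its own
steps, and the part which does so is itself a quantum system. Every step reveals
something about the state of this part and therefore disturbs it. The
disturbances accumulate until the machine falls out of time, and this limits how
long it can run at a given rate.

Several physical limits on computation are known. Margolus and Levitin \cite{ml}
and Lloyd \cite{lloyd} related speed to energy, although Jordan \cite{jordan}
showed that energy alone does not bound the logical clock rate. Ng \cite{ng}
applied the clock argument of Salecker and Wigner \cite{sw} to computers. In his
terms a machine with period $\tau$ and running time $T$ makes $I=T/\tau$ steps.
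Pati, Jain, Mitra and Ramanna \cite{pati} took its speed to be $v=I/\tau$ and
proposed the bound
\begin{equation}
vT=I^2\le {\cal N}Q,\qquad Q=m_0c^2T_0/\hbar ,
\label{source}
\end{equation}
for ${\cal N}$ constituents of mass $m_0$ and lifetime $T_0$. They set $Q=2^n/n$,
with an integer $n$ that labels the fundamental interaction. Their argument
combines an estimate of wave-packet spreading with an empirical mass--lifetime
relation.

The theory of autonomous clocks \cite{rlr,erker,woods} allows the number of steps
to be studied exactly. Its usual figure of merit, the accuracy, counts the ticks
made before the timing uncertainty reaches one period. With $d$ classical states
the accuracy is at most $d$ \cite{as,woods}. Woods {\em et al.} \cite{woods}
constructed quantum clocks of accuracy $d^{2-o(1)}$. Yang and Renner \cite{yr}
proved the upper bound $(2\pi e+o(1))d^2$ for the first tick, and hence for
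clocks that reset after each tick. Quadratic growth has since been regarded as
the quantum limit \cite{dost}, while the best clock has remained unknown even
among those that reset \cite{olamaei}. Two developments suggest looking beyond
resetting. Correlations between ticks can suppress timing errors in quantum
transport \cite{meier}. Also, Baker {\em et al.} \cite{baker} found that the
coherence of a laser beam can grow as the fourth power of the number of stored
excitations, and no faster if the beam is close to ideal. That result is the
closest antecedent of our construction. It concerns the phase of a field, whereas
a computer needs exactly one irreversible event in every period.

Here we ask for the largest $I$, and so the largest $vT$, that $d$ levels allow
when any interaction is permitted. We first obtain the sharp limit $4d^2$ for
machines that reset, Eq.~(\ref{first}). Our main result is that machines which
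keep their coherence from step to step can sustain of order $d^4$ steps, and that
this is optimal under the standard description of clock noise,
Eq.~(\ref{main}). Their long-run accuracy is also at least of order $d^4$,
Eq.~(\ref{longrun}). Finally we prove a polynomial limit with no assumption on
the noise, Eq.~(\ref{general}). To our knowledge no such limit was known for
quantum clocks that do not reset.

First, let us fix the model, which is that of Refs.~\cite{woods,yr}. A
{\em machine} is a $d$-level system with an initial state $\rho_0$ and a
time-independent Lindblad equation
\begin{equation}
\dot\rho={\cal L}_0\rho+{\cal J}\rho,\qquad
{\cal J}\rho=\sum_\alpha J_\alpha\rho J_\alpha^\dagger .
\end{equation}
Each jump $J_\alpha$ is a step. The term ${\cal L}_0$ contains the Hamiltonian,
all anticommutator terms and any unobserved jumps. The step times
$t_1<\dots<t_n$ have the joint density
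\begin{equation}
\tr\big[{\cal J}e^{(t_n-t_{n-1}){\cal L}_0}\cdots
{\cal J}e^{t_1{\cal L}_0}\rho_0\big].
\label{density}
\end{equation}
The record is thus the outcome of a positive operator-valued measure ${\cal E}$
on the initial state. After any time $s$, the later steps, timed from $s$, are
the outcome of the same measure on the conditional state at $s$. Replacing
$J_\alpha$ by $J_\alpha\otimes U$ applies a unitary $U$ to a data register at
each step and leaves (\ref{density}) unchanged. Hence $d$ needs to count only the
levels that affect the timing.

We set $\hbar=\tau=1$ and write $y_k=t_k-k$ for the error of step $k$. Fix a
tolerance $0<\epsilon\le1/4$. The machine {\em keeps its schedule} for $I$ steps
if
\begin{equation}
\Pr\big(|y_k|\le\epsilon\ \text{for all }k\le I\big)\ge\tfrac12 .
\label{schedule}
\end{equation}
It has {\em standard noise} over $I$ steps if, for all real $c_1,\dots,c_I$,
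\begin{equation}
\E\Big(\sum_{k\le I}c_ky_k\Big)^2\le
\epsilon^2\sum_{k\le I}\Big(c_k^2+\frac{\bar c_k^{\,2}}{I}\Big),
\qquad \bar c_k=\sum_{j=k}^Ic_j .
\label{noise}
\end{equation}
The right side is what one gets from independent jitter of size $\epsilon$ plus a
random walk that grows to size $\epsilon$ in $I$ steps. These are the white phase
noise and white frequency noise of time metrology. The accuracies of the first
step and of the long run are
\begin{equation}
R_1=\frac{(\E t_1)^2}{\Var t_1},\qquad
R_\infty=\lim_{n\to\infty}\frac{(\E t_n)^2}{n\Var t_n}.
\end{equation}
They coincide if every step resets the machine to $\rho_0$. Below, $C$ denotes a
positive absolute constant that may change from line to line. Constants implied
by $O(\cdot)$ may depend on $\epsilon$.

We begin with an inequality which expresses that the expected remaining time is
an observable with at most $d$ values. The classical expected remaining time was
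used by Aldous and Shepp \cite{as}. Let $A=\sum_{k\le m}c_kt_k$ with
$\sum_kc_k=1$, and suppose that $A$ has mean $\mu$ and finite variance. Put
$\rho_s=e^{s{\cal L}_0}\rho_0$, so that $\tr\rho_s=\Pr(t_1>s)$. Delaying all
steps by $s$ adds $s$ to $A$. Therefore
\begin{equation}
\E\big[(A-\mu)^2;\,t_1>s\big]=\int(A+s-\mu)^2\,\tr(\rho_s\,d{\cal E}).
\label{shift}
\end{equation}
Restrict ${\cal E}$ to the span of the supports of the $\rho_s$. Every state on
this space is dominated by a multiple of a finite sum of the $\rho_s$, so $A$ has
a finite second moment in it. Thus $X=\int A\,d{\cal E}$ is a Hermitian operator
with at most $d$ eigenvalues. For real $x$ and a unit vector $\phi'$, the
Cauchy--Schwarz inequality gives
$|\langle\phi'|X-x|\phi\rangle|^2\le\int(A-x)^2\langle\phi|d{\cal E}|\phi\rangle$.
This means $(X-x)^2\le\int(A-x)^2d{\cal E}$, and (\ref{shift}) yields
\begin{equation}
\E\big[(A-\mu)^2;\,t_1>s\big]\ge
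\Pr(t_1>s)\,\operatorname{dist}(\mu-s,\operatorname{spec}X)^2 .
\label{gap}
\end{equation}

Take $A=t_1$ and $0\le s\le\mu$. On the remaining event $t_1\le s$ we have
$(t_1-\mu)^2\ge(\mu-s)^2$. So $\Var t_1$ is at least the squared distance from
$\mu-s$ to $\{0\}\cup\operatorname{spec}X$. Since $\tr\rho_0X=\mu$, some
eigenvalue is at least $\mu$, and the others cut $[0,\mu]$ into at most $d$
intervals. Placing $\mu-s$ at the middle of the longest gives
$\Var t_1\ge(\mu/2d)^2$. For every machine with finite $\Var t_1$, and every $d$,
we therefore have
\begin{equation}
R_1\le4d^2 .
\label{first}
\end{equation}

The constant cannot be lowered. Note that any contraction semigroup $e^{tG}$
defines a machine: take ${\cal L}_0\rho=G\rho+\rho G^\dagger$ and any completely
positive ${\cal J}$ with $\tr{\cal J}\rho=\tr\Gamma\rho$, where
$\Gamma=-G-G^\dagger$. Apply this to the shifts $\phi(x)\mapsto\phi(x+t)$ on the
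span of $e^{(-\beta/2+ij)x}$, $0\le j<d$, in $L^2(0,\infty)$. The first step then
has density $|\phi(t)|^2$. We obtain every density proportional to
$e^{-\beta t}|p(e^{it})|^2$ with $\beta>0$ and a polynomial $p$ of degree below
$d$. Battagliola and Peralta \cite{bp} proved that this family contains densities
whose variance is at most $(1+o(1))/(2d-1)^2$ times their squared mean. Hence the
supremum of $R_1$ is $(4-o(1))d^2$. In turn, (\ref{first}) shows that their
constant is optimal for that family.

The same inequality limits machines that do not reset. Assume standard noise and
let $A$ be the average of the first $m=\lceil\sqrt I\rceil$ step times. By
(\ref{noise}), $\Var A\le\epsilon^2(1/m+m/I)\le3\epsilon^2/\sqrt I$. Also
$\E y_1^2\le1/8$, so $\Pr(t_1>1/2)\ge1/2$. For some $s\in[0,1/2]$ the point
$\mu-s$ is at least $1/4d$ from all eigenvalues of $X$, and (\ref{gap}) gives
$\Var A\ge1/(32d^2)$. Every machine with standard noise thus obeys
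\begin{equation}
I\le96^2(\epsilon d)^4 .
\label{upper}
\end{equation}

Now we construct a machine that attains this order. The idea is to store the
timing to a precision $1/d$ but to read it only to a precision $\epsilon$. Each
reading changes the energy by about $1/\epsilon$, which is a small part of the
available range $d$. We shall undo this change at a cost of order
$\epsilon^{-2}d^{-4}$ in timing variance. We describe an ideal process on a line,
and afterwards realise it with $d$ levels.

Let $[Y,P]=i$ on $L^2(\mathbb R)$, where $Y$ stands for the offset of the
schedule. Put $a=\epsilon/2$ and $\psi(x)=a^{-1/2}\psi_1(x/a)$, where $\psi_1$ is
a fixed smooth, real, even function of unit norm supported in $[-1,1]$. The
momentum density $\kappa(\xi)$ of $\psi$ decays faster than any power. It has
second moment $C/a^2$ and, being analytic, is positive almost everywhere. With
$r=100$, define the probability densities
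\begin{equation}
q(p)\propto\cos^{2r}\!\Big(\frac{\pi p}{2d}\Big)\,{\bf 1}_{|p|\le d},
\qquad Z=q*\kappa>0 .
\end{equation}
A profile of this kind also appears in the laser of Ref.~\cite{baker}. The
initial momentum wave function is $\sqrt q$. It has $\langle Y\rangle=0$ and
$\langle Y^2\rangle=\sigma_0^2=C/d^2$.

Cycle $k$ consists of a reading and a repair. The reading has Kraus operators
$\psi(Y-y)$, $y\in\mathbb R$, and its outcome is $y_k$. The repair has Kraus
operators
\begin{equation}
K_\xi=e^{-i\xi Y}g(P,\xi)
=\sqrt{\kappa(\xi)}\,\sqrt{q(P)}\;e^{-i\xi Y}Z(P)^{-1/2},
\qquad g(p,\xi)^2=\frac{\kappa(\xi)\,q(p-\xi)}{Z(p)} .
\label{repair}
\end{equation}
They are normalised because $\int g^2d\xi=1$. Averaged over its outcome, the
reading multiplies the position kernel of the state by
$\int\psi(x-y)\psi(x'-y)dy=\int\kappa(\xi)e^{i\xi(x-x')}d\xi$. It is thus a
random momentum kick, which turns the density $q$ into $Z$. The repair draws a
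kick from its Bayesian posterior and subtracts it, in the manner of Petz's
recovery map \cite{petz}. It turns $Z$ back into $q$ exactly. Moreover, by
(\ref{repair}), every conditional state at the start of a cycle has its momentum
in $[-d,d]$.

The reading does not change the distribution of $Y$ on average. For the repair,
write $Y=i\partial_p$ and use $\int g\,\partial_pg\,d\xi=0$. One finds that, on
average over $\xi$, it preserves $\langle Y\rangle$ in each input state and adds
the expectation of $\int(\partial_pg)^2d\xi$ to $\langle Y^2\rangle$. The mean
increase is therefore the same in every cycle. Let $\ell=q'/q$. Since
$\partial_pg=\frac12g\,[\ell(p-\xi)-Z'(p)/Z(p)]$, this increase is
\begin{equation}
D=\iint Z\,(\partial_pg)^2\,d\xi\,dp
=\tfrac14\,\E\big(\ell(p)-\E[\ell(p)\,|\,p+\xi]\big)^2 ,
\end{equation}
where on the right $p$ and $\xi$ are independent with densities $q$ and $\kappa$.

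To bound $D$, put $u=d-|p|$. Then $|\ell|\le C/u$, $|\ell'|\le C/u^2$ and
$\E u^{-j}\le Cd^{-j}$ for $j\le6$. A conditional expectation minimises the
squared error, so we may replace it by $\tilde\ell(p+\xi)$, where
$\tilde\ell=\ell$ on $[1-d,d-1]$ and $\tilde\ell=0$ elsewhere. If $u\ge2$ and
$|\xi|\le u/2$, the error is at most $C|\xi|/u^2$. If $u\ge2$ and $|\xi|>u/2$,
which has probability $O(u^{-6})$ given $p$, it is at most $C$. If $u<2$, its
square is at most $Cu^{-6}$. Adding the three cases gives
$D\le Ca^{-2}d^{-4}+O(d^{-6})$, so for large $d$
\begin{equation}
D\le\frac{C}{a^2d^4}.
\end{equation}
We may then choose $I=\lfloor c_*(\epsilon d)^4\rfloor$, with an absolute
constant $c_*>0$ so small that $ID\le a^2/100$ and $\sigma_0^2\sqrt I\le a^2/100$.

Let $z_k$ be the mean of $Y$ just after reading $k$, conditioned on all outcomes
so far. It is a martingale with $\E z_k^2\le\sigma_0^2+(k-1)D$. The conditional
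state is supported within $a$ of $y_k$, so $|z_k-y_k|\le a$. Doob's inequality
gives
\begin{equation}
\Pr\Big(\max_{k\le I}|y_k|>\epsilon\Big)\le
\frac{\sigma_0^2+ID}{a^2}\le\frac1{50}.
\label{idealmax}
\end{equation}
Next, $\int y\,\psi(Y-y)^2dy=Y$. For $j<k$ it follows that
$\E y_jy_k=\E y_jz_j$, and that this equals the mean of $Y^2$ before reading $j$.
Hence, with $\sigma_\psi^2=\int x^2\psi^2dx\le a^2$,
\begin{equation}
\E y_jy_k=\sigma_\psi^2\delta_{jk}+\sigma_0^2+(\min(j,k)-1)D .
\label{cov}
\end{equation}
We have $\sum_{j,k}c_jc_k\min(j,k)=\sum_k\bar c_k^{\,2}$ and
$\bar c_1^{\,2}=\sum_kc_k(\bar c_k+\bar c_{k+1})
\le\sqrt I\sum_k(c_k^2+\bar c_k^{\,2}/I)$. So the ideal process satisfies
(\ref{noise}) even with $\epsilon^2/2$ in place of $\epsilon^2$.

To fit this process into $d$ levels we need the state to be confined in $Y$ as
well as in $P$. Let $\lambda^2$ be the probability, averaged over outcomes, that
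$|Y-y_k|>3/8$ after repair $k$. For the initial state put $k=0$ and $y_0=0$. We
show that, uniformly in $k$,
\begin{equation}
\lambda=O(d^{-r/2}).
\label{local}
\end{equation}
For $k=0$ this follows from $\langle Y^{2r}\rangle\le Cd^{-2r}$. For $k\ge1$,
replace $Z^{-1/2}$ in (\ref{repair}) by $b=(Z+\delta)^{-1/2}$ with
$\delta=d^{-r-1}$. The mean squared norm of the resulting error is
\[
\int Z\big(1-\sqrt Z\,b\big)^2dp\le\int\min(Z,\delta)\,dp
\le4d\delta+\Pr(|\xi|>d)=O(d^{-r}).
\]
The form of $q$ gives $|q^{(j)}|\le Cd^{-j-1}(dq)^{1-j/2r}$ for $j\le2r$. By
Jensen's inequality the same holds for $Z$, so $|Z^{(j)}|\le Cd^{-j/2}(Z+\delta)$.
The chain rule then gives $|b^{(j)}|\le Cd^{-j/2}b$. In the supremum norm,
\[
\|b\|\le d^{(r+1)/2},\quad \|b^{(2r)}\|\le Cd^{(1-r)/2},\quad
\|\sqrt q\|\le Cd^{-1/2},\quad \|(\sqrt q)^{(r)}\|\le Cd^{-r-1/2}.
\]
Convolve $b$ and $\sqrt q$ with a fixed Schwartz function whose Fourier transform
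equals one near zero and vanishes outside $[-1/8,1/8]$. By Taylor's theorem this
changes a function by at most a constant times the supremum of its $j$th
derivative. The operator $\sqrt{q(P)}e^{-i\xi Y}b(P)$ therefore changes by at
most $Cd^{-r/2}$ in norm, for all $\xi$. The new operator enlarges supports in
$Y$ by at most $1/4$, and its input is supported within $a\le1/8$ of $y_k$. This
proves (\ref{local}).

It is convenient to use the remaining time $x=1+Y-y_k$ as the coordinate after
step $k$. A reading with waiting time $w=t_{k+1}-t_k$ is then the isometry
\begin{equation}
(\Phi f)(x,w)=\psi(x)f(x+w),\qquad w\in\mathbb R .
\end{equation}
It is followed by the repair, which commutes with translations up to a phase, and
by a translation by $+1$. Each cycle starts from a state with momentum in $[-d,d]$
whose part outside $[5/8,11/8]$ has mean squared norm $\lambda^2$.

We can now define the machine. Put $\gamma=(r/4)\ln d$ and
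$S(x)=\int_{-\infty}^x\psi^2$. Its Hilbert space is
\begin{equation}
V=\operatorname{span}\big\{e^{(-\gamma+i\pi j)x}:\
-\lfloor d/2\rfloor\le j<\lceil d/2\rceil\big\},\qquad
\|\phi\|_S^2=\int S|\phi|^2dx .
\end{equation}
This space has dimension $d$ and is invariant under $G=\partial_x$. Integration
by parts gives $\langle\phi|\Gamma|\phi\rangle=\int\psi^2|\phi|^2dx$, so the shifts
$e^{tG}$ are contractions. Let $\Pi:L^2(\mathbb R)\to V$ be the orthogonal
projection in the norm $\|\cdot\|_S$, which is a contraction because $S\le1$. To
{\em load} a state of the line into $V$, apply the channel
$\rho\mapsto\Pi\rho\Pi^\dagger+\tr[(1-\Pi^\dagger\Pi)\rho]\rho_*$, where $\rho_*$
is any fixed state. The map ${\cal J}$ multiplies by $\psi$, which takes $V$ into
$L^2(\mathbb R)$, and then repairs, translates by $+1$ and loads. It is a
completely positive map on $d\times d$ matrices with
$\tr{\cal J}\rho=\tr\Gamma\rho$. The line serves only to write this map down and
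is no part of the machine. We obtain $\rho_0$ by loading the ideal initial state.

In the branch where loading acts as $\Pi$, the machine follows the ideal process
with $\Phi$ replaced by the contraction
$(\Phi'f)(x,w)={\bf 1}_{w>0}\,\psi(x)(\Pi f)(x+w)$. Integrating separately over
negative and positive $w$ gives
\begin{equation}
\|(\Phi-\Phi')f\|^2=\int(1-S)|f|^2dx+\|f-\Pi f\|_S^2 .
\label{steperror}
\end{equation}
Let $f$ be a unit vector with momentum in $[-d,d]$, and let $\lambda_f$ be its
norm outside $[5/8,11/8]$. The first term is at most $\lambda_f^2$. For the
second, take a smooth $0\le\chi\le1$ that equals one on $[5/8,11/8]$ and is
supported in $[1/2,3/2]$. Expand the 2-periodic extension of $e^{\gamma x}\chi f$
as $\sum_j\alpha_je^{i\pi jx}$. Then
\[
\sum_{j\in\mathbb Z}\alpha_je^{(-\gamma+i\pi j)x}
=\sum_{l\in\mathbb Z}e^{-2\gamma l}(\chi f)(x-2l).
\]
On the right, the terms with $l<0$ lie where $S=0$, and those with $l>0$ have
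total norm $O(e^{-2\gamma})=O(d^{-r/2})$. On the left, an index missing from $V$
has $|j|\ge d/2$, so $|\pi j-p|\ge|j|$ for all momenta $p$ in $f$. Writing $f$ as
a Fourier integral and integrating by parts $m$ times gives
$|\alpha_j|\le C_m\sqrt d\,\gamma^me^{3\gamma/2}|j|^{-m}$ for every $m$. The
missing terms together therefore have an $S$-norm that falls faster than any
power of $d$. Hence $\|f-\Pi f\|_S\le\lambda_f+O(d^{-r/2})$.

Keep all outcomes in registers, so that $n$ cycles produce one vector, and
replace $\Phi$ by $\Phi'$ one cycle at a time, starting with the last. Each
difference $\Phi-\Phi'$ acts on an ideal state and is followed by contractions.
By (\ref{local}) and (\ref{steperror}), the final vectors differ by
$O(nd^{-r/2})$. The law of the machine's waiting times dominates the measure
given by the primed vector. Its total variation distance from the ideal law is
thus also $O(nd^{-r/2})$. For $n\le d^5$ we can therefore couple the two records
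so that they differ with probability $O(d^{-45})$.

This rare event does not spoil the second moments. Since $e^{2G}=e^{-2\gamma}$ on
$V$, a wait exceeds $2l$ with probability $e^{-4\gamma l}$ from any state, for
every positive integer $l$. So $\E y_k^4\le Ck^4$ for the machine. By the
Cauchy--Schwarz inequality, the rare event adds to
$\E(\sum_{k\le n}c_ky_k)^2$ at most
\begin{equation}
O(n^3d^{-45/2})\sum_kc_k^2=O(d^{-7})\sum_kc_k^2 .
\label{transfer}
\end{equation}
For large $d$ the machine thus has standard noise over $I$ steps, and by
(\ref{idealmax}) it keeps its schedule with probability above $0.9$. Let
$I_{\max}$ be the largest $I$ for which some $d$-level machine satisfies both
(\ref{schedule}) and (\ref{noise}). Together with (\ref{upper}), we have proved
that for every $0<\epsilon\le1/4$ and all $d\ge d_0(\epsilon)$,
\begin{equation}
\big\lfloor c_*(\epsilon d)^4\big\rfloor\le I_{\max}\le96^2(\epsilon d)^4 .
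\label{main}
\end{equation}
The largest product $vT=I^2$ for such machines is therefore of order
$(\epsilon d)^8$.

The gain persists for arbitrarily long runs. Take $\epsilon=1/4$ and modify
${\cal J}$ so that each step resets the machine to $\rho_0$ with probability
$1/I$. The record splits into independent blocks. A block has a geometric number
$M$ of steps, with $\E M=I$ and $\E M^2\le2I^2$, and lasts a time $B=M+y_M$. Here
$M$ is independent of the unmodified dynamics. Using (\ref{cov}) and
(\ref{transfer}) for $M\le d^5$, and $\E y_k^2\le Ck^2$ for the exponentially
rare longer blocks, we get $\E y_M^2\le\epsilon^2$ for large $d$. For such a
regenerative process with finite second moments, $\E t_n/n\to\mu=\E B/\E M$ and
$\Var t_n/n\to\E(B-\mu M)^2/\E M$ \cite{smith}. In our case $\mu\ge3/4$, and
$B-\mu M=y_M-M\E y_M/I$ has second moment at most $6\epsilon^2$. Hence
\begin{equation}
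R_\infty\ge I\ge d^4/C ,
\label{longrun}
\end{equation}
whereas (\ref{first}) gives $R_\infty\le4d^2$ for every machine that resets at
each step.

Next we drop the assumption of standard noise and suppose only (\ref{schedule}).
The idea is that errors which stay bounded for a long time must either reveal the
phase of the machine very precisely or be correlated over many time scales, and
both cost memory. We may assume $I\ge64$. Let $n$ be the largest power of two
with $n\le I$, and let $y=(y_1,\dots,y_n)$ be conditioned on the event in
(\ref{schedule}). It has a bounded density supported in $[-1/4,1/4]^n$, so all
differential entropies $h$ below are finite. Write
$h_i=h(y_i|y_1,\dots,y_{i-1})$. For a window $W$ of consecutive indices, let
$\Delta y_W$ be the vector of successive differences within it.

Let $W=\{k+1,\dots,k+m\}$. In the spirit of Ref.~\cite{yr}, we cut the run at a
random time $k+1/2+s$, with $s$ independent and uniform on $[-1/4,1/4]$. On our
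event the cut lies between steps $k$ and $k+1$. The unnormalised state at the cut
is at most its trace times the identity. By (\ref{density}), the conditioned
density of $(y_{\le k},y_W)$ is therefore at most
\[
2d\;p_1(y_{\le k})\,p_2(y_W-s{\bf 1}).
\]
Here $p_1$ is the unconditioned density of the past, and $p_2$ is, up to a fixed
translation, the density of the first $m$ steps from the maximally mixed state.
Both integrate to at most one. Taking logarithms, averaging, and using the
positivity of relative entropy, we find
$h(y_W-s{\bf 1})\le\sum_{i\in W}h_i+\ln2d$. On the other hand
$h(y_W-s{\bf 1})\ge h(\Delta y_W)+h(s)$ and $h(s)=-\ln2$. Thus
\begin{equation}
h(\Delta y_W)\le\sum_{i\in W}h_i+\ln4d .
\label{window}
\end{equation}

Fix $2\le m\le n/4$, put $\eta=m/n$, and let $W$ run over the $n$ cyclic windows
of length $m$. Fewer than $m$ of them wrap around. For those, apply
(\ref{window}) to the two pieces and use subadditivity and $h(y_1-y_n)\le0$.
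Since also $h(y_j)\le0$, we obtain
\begin{equation}
F(y)\equiv\frac1n\Big[\sum_Wh(\Delta y_W)+\sum_jh(y_j)-m\,h(y)\Big]
\le(1+\eta)\ln4d .
\label{Fupper}
\end{equation}

To bound $F$ from below we use Lieb's theorem on the Brascamp--Lieb inequality
\cite{lieb} in its entropy form \cite{cce}. For surjective linear maps $B_j$ and
weights $\omega_j>0$, it states that the supremum of
$h(y)-\sum_j\omega_jh(B_jy)$ over random vectors with finite entropy and second
moments equals the supremum over centred nondegenerate Gaussians. So it suffices
to bound $F$ for a Gaussian with covariance $\Sigma$.

We may also take $\Sigma$ to be circulant. The matrix geometric mean obeys
$\det(\Sigma\#\Sigma')=(\det\Sigma\det\Sigma')^{1/2}$ and
$B(\Sigma\#\Sigma')B^{T}\le(B\Sigma B^{T})\#(B\Sigma'B^{T})$ \cite{ando}. Hence
$F(\Sigma\#\Sigma')\le[F(\Sigma)+F(\Sigma')]/2$. Now $F$ is invariant under
cyclic shifts, and the mean is symmetric in its arguments. Taking in succession
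the mean of $\Sigma$ with its shifts by $n/2,n/4,\dots,1$ makes it circulant
without increasing $F$. As $F$ is invariant under scaling, we set $\Var y_j=1$.

Write the partial autocorrelations of this stationary sequence as
$\tanh\theta_l$. Then $h_l-h_{l+1}=\ln\cosh\theta_l$, and we define
\[
E_m=\sum_{j\le m}(h_j-h_m)=\sum_{l<m}l\ln\cosh\theta_l .
\]
We have $h(y_W)=mh_m+E_m$ and $h(y)\le nh_m+E_m$. For $W=\{1,\dots,m\}$ the
variance of $y_1$ given $\Delta y_W$ is $1/\Omega$, where
$\Omega={\bf 1}^{T}\Sigma_W^{-1}{\bf 1}$. It follows that
\[
F\ge(1-\eta)E_m+h(\Delta y_W)+h(y_1)-h(y_W)=(1-\eta)E_m+\tfrac12\ln\Omega .
\]
The quadratic form of $\Sigma_W^{-1}$ is the sum of the squared normalised
prediction errors. By the Durbin--Levinson recursion \cite{bd}, the prediction
error filter of order $j$ has coefficient sum $\prod_{l\le j}(1-\tanh\theta_l)$
and error variance $\prod_{l\le j}(1-\tanh^2\theta_l)$. Therefore
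$\Omega=\sum_{j=0}^{m-1}\exp(-2\sum_{l\le j}\theta_l)$. In particular
$\Omega\ge1$ and $\Omega\ge m\exp(-2\sum_{l<m}|\theta_l|)$. The geometric mean of
these two bounds gives
\[
F\ge\tfrac14\ln m+\sum_{l<m}
\Big[(1-\eta)\,l\ln\cosh\theta_l-\tfrac12|\theta_l|\Big].
\]
For $0\le x\le1$ one has
$\sup_\theta(x\theta-\ln\cosh\theta)=\sum_{j\ge1}x^{2j}/[2j(2j-1)]\le x^2/2+x^4$.
With $l'=(1-\eta)l\ge3/4$, the $l$th bracket is thus at least
$-1/(8l')-1/(16l'^3)$. Summing over $l$, we get
\begin{equation}
F\ge\frac{1-2\eta}{8}\ln m-\frac12 .
\label{Flower}
\end{equation}

If $n>4d$, choose $m=\lfloor n/\ln n\rfloor$. Then $\eta\ln4d\le1$ and
$\eta\ln m\le1$, and (\ref{Fupper}) and (\ref{Flower}) give $m\le e^{14}(4d)^8$.
If $n\le4d$ there is nothing to prove. We conclude that every machine which keeps
its schedule for $I$ steps, whatever its interactions and its noise, obeys
\begin{equation}
I\le Cd^8\ln2d,\qquad vT\le Cd^{16}(\ln2d)^2 .
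\label{general}
\end{equation}

Let us compare these results with the proposal (\ref{source}). Our machine needs
only moderate couplings. Its decay operator has $\tr\Gamma=2\gamma d$. In an
orthonormal basis where $G$ is triangular, the off-diagonal entries of $G$ are
entries of $-\Gamma$. So $\|G\|\le\pi d+\gamma+2\gamma d$, and with units
restored the Hamiltonian and $\hbar\Gamma$ have norms at most
$C\hbar d\ln d/\tau$. Build the machine, with $\epsilon=1/4$, from ${\cal N}$
two-state particles, so that $d=2^{\cal N}$, and let each particle decay at the
rate $1/T_0$ regardless of its state. The choice $\tau=C\hbar d/m_0c^2$ keeps
both norms below the total rest energy ${\cal N}m_0c^2$. The probability of any
decay during the run is at most ${\cal N}(I+1)\tau/T_0\le C{\cal N}d^5/Q$. For
large $Q$, take the largest ${\cal N}$ for which the last expression is below
$1/10$. The machine then keeps its schedule for
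\begin{equation}
I\ge\frac1C\Big(\frac{Q}{\ln Q}\Big)^{4/5}
\end{equation}
steps, while (\ref{source}) would allow only $C(Q\ln Q)^{1/2}$. The mass and
lifetime of the constituents therefore do not impose (\ref{source}) on the
internal steps of a computer in this model. This does not contradict the argument
of Salecker and Wigner, which concerns the position of a freely moving clock read
by light signals.

Error correction does not evade our upper bounds. Ancillas that retain
information and affect the timing are counted in $d$, and memoryless correction
is part of the Lindblad generator. The bounds also fix the entropy capacity
$k_B\ln d$ needed for timing, to within a factor of two. At fixed tolerance, $I$
steps require $\ln d\ge(1/8-o(1))\ln I$, and $\ln d=\frac14\ln I+O(1)$ is enough.

In conclusion, the product of speed and running time of an autonomous quantum
computer is limited by the number of levels that control its timing. Resetting
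these levels at each step limits the accuracy to $4d^2$. Reading them gently and
repairing the disturbance raises it to at least order $d^4$. We have proved that
the fourth power is optimal only for standard noise. For arbitrary noise the best
exponent for keeping a schedule lies between 4 and 8, and we have not obtained an
upper bound on $R_\infty$ for machines that do not reset. Our construction is
asymptotic, and it uses arbitrary couplings among the $d$ levels and an ideal
memoryless environment. Whether few-body interactions can reach the same order
remains open.

\end{document}
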